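# Disjoint Paths and Minor Testing in Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $k$, we give a parallel algorithm that decides the $k$-Disjoint Paths problem in undirected graphs with high probability, using polylogarithmic depth and near-linear expected work. A deterministic version uses near-quadratic work, so the problem is in NC.

To our knowledge, membership in NC was known only for $k\le2$ [Khuller, Mitchell, Vazirani, SICOMP'92], and the best published sequential bound was $(n+m)^{1+o(1)}$ [Korhonen, Pilipczuk, Stamoulis, FOCS'24]. One part of our algorithm also tests for any fixed minor, deterministically, in linear time or in near-linear work and polylogarithmic depth. The main step uses the path-handshaking idea of Jiang and Mukhopadhyay [STOC'23] to perform many Robertson–Seymour clique reductions at once.

## 1 Introduction

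In the *$k$-Disjoint Paths* problem we are given an undirected graph $G$ with $n$ vertices and $m$ edges, and distinct terminals $s_1,t_1,\dots,s_k,t_k$. The question is whether $G$ has vertex-disjoint paths joining $s_i$ to $t_i$ for all $i$. In *$H$-Minor Testing*, the question is whether a fixed graph $H$ is a minor of $G$.

These two problems are the algorithmic core of graph minor theory. In the sequential setting, Robertson and Seymour [RS95] solved both in $O(n^3)$ time for fixed $k$ and $H$. Kawarabayashi, Kobayashi and Reed [KKR12] improved this to $O(n^2)$, and Korhonen, Pilipczuk and Stamoulis [KPS24] to $(n+m)^{1+o(1)}$. Korhonen [Kor25a, Kor25b] later gave faster sequential algorithms for the kinds of decompositions used in [KPS24]. Linear time is known in special cases, such as planar graphs [RRSS93] and $k=2$ [KLR15].

**Parallel Disjoint Paths.** We use the CRCW PRAM model. The *work* of an algorithm is its total number of operations, and its *depth* is its number of parallel steps. The polylogarithmic-depth algorithms we know of handle

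1. many disjoint paths between a single pair of vertices [KS91],
2. the case $k=2$ [KMV92],
3. graphs of bounded treewidth [BH98], and
4. particular minor-closed properties, such as bounded genus [EK14].

We know of no NC algorithm for three terminal pairs in general graphs, or for an arbitrary fixed minor.

**Challenges.** The sequential algorithms repeatedly find a vertex whose deletion does not change the answer. Such a vertex comes from a flat wall or from a large clique minor, and deleting it can destroy the certificates of the other vertices. Clique minors are especially troublesome. What can be deleted near a clique minor depends on its minimum vertex cut from the terminals. A graph can have linearly many clique minors, whose cuts may be large-sided, overlapping, and expensive to compute one by one.

### 1.1 Our Result

Throughout, $k$ and $H$ are constants. The notation $\tilde O$ hides constants that depend on them, and a power of $\log(n+m)$ whose exponent does not.

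**Theorem 1.1** (Informal; see Theorem 2.4). *For every fixed $k$, $k$-Disjoint Paths is in NC. With randomization it can be decided in $\tilde O(n+m)$ work and $\tilde O(1)$ depth.*

**Theorem 1.2** (Informal; see Theorem 2.5). *For every fixed $H$, $H$-Minor Testing can be solved deterministically in linear time, and in $\tilde O(n+m)$ work and $\tilde O(1)$ depth.*

By the Graph Minor Theorem [RS04], Theorem 1.2 extends to every minor-closed property. Our algorithms solve the decision problems. Each contains a finite table depending on $k$ or $H$, and the constants are enormous.

### 1.2 Techniques

Each round shrinks the instance without changing its answer. There are two cases.

**Dense minors: isolation and handshaking (Lemma 2.3).** Suppose a vertex set $Z$ contains no terminal, has few neighbors, and contains a large clique minor that is well linked to those neighbors. Robertson and Seymour showed that $Z$ then behaves like a clique on its neighbors. We need to find many such sets and replace them simultaneously.

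We take the method from the distributed vertex cut algorithm of Jiang and Mukhopadhyay [JM23]. They sample sources at a rate inversely proportional to the size of the sought set, and search for augmenting paths from all sources in parallel. Their *path-handshaking lemma* says that if two searches meet, then one can reach the source of the other. They use it to relieve congestion. We use its contrapositive: searches that get stuck without reaching another source have explored sets that do not touch, so those sets can be replaced independently.

Related uncrossing and sampling arguments appear in work on isolating cuts [LP20, LNPSY21]. Cutting off clique minors along small separations is also central to [KPS24].

The searches must have low depth. We show that the sought set is covered by a constant number of precomputed units, and find these by branching (Lemma 4.1). This builds on the local cut algorithms of [CHILP17, FNSYY20]. Jiang and Yun [JY25] gave a different, randomized, parallel local cut algorithm. Within the units, we use the fact that a residual graph of few paths is undirected away from those paths, as in [KS91] and the path-centered clustering of [JM23].

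**No dense minor: replacing small pieces (Lemma 2.2).** Baste, Sau and Thilikos [BST23] proved that a minor-free graph with a boundary is equivalent, for minor testing, to a graph of size *linear* in the boundary. We either find a dense minor or cut the graph into constant-size pieces to which this theorem applies profitably. The cutting uses the star contraction of [CHW08]. Replacing many pieces at once is in the spirit of [BH98, FLMS12].

### 1.3 Open problems

- **Derandomization.** Can $k$-Disjoint Paths be decided deterministically in near-linear work and polylogarithmic depth?
- **Search.** Can the paths themselves be found within the same bounds? Our replacements preserve the answer, but do not show how to lift a solution.
- **Distributed networks.** Can the problem be decided in the CONGEST model in rounds near-linear in the diameter plus $\sqrt n$?

## 2 Overview

Two instances are *equivalent* if they have the same answer. Before each round we delete isolated non-terminal vertices, keeping $|V(H)|$ of them in minor testing. We may therefore assume $n=O(m+1)$.

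The two subroutines communicate through the following weighted notion of a dense minor.

**Definition 2.1** (Spread minor). A *marked minor* consists of disjoint connected vertex sets, called *clusters*, and a nonempty set $E^*$ of *marked* edges, each joining two different clusters. Let $\mu(a)$ be the largest number of marked edges between cluster $a$ and any single other cluster, and let $\mu=\sum_a\mu(a)$. The marked minor is *$D$-spread* if $|E^*|\ge D\mu$.

**Lemma 2.2** (ShrinkOrSpread; proof in Section 5). *Fix one of the two problems and an integer $D\ge1$. There are constants $\beta>0$ and $m_0$, and a deterministic algorithm that, on an instance with $m\ge m_0$ edges, returns either*

- *an equivalent instance with at most $(1-\beta)m$ edges, or*
- *a $D$-spread marked minor with at least $\beta m$ marked edges.*

*It runs in $O(m)$ time, or in $\tilde O(m)$ work and $\tilde O(1)$ depth.*

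**Lemma 2.3** (IsolatingCliques; proof in Section 4). *For every $k$ there is a $D$ with the following property. Given an instance of $k$-Disjoint Paths and a $D$-spread marked minor with $w$ marked edges, we can compute in $\tilde O(1)$ depth*

- *(a) with $\tilde O(m)$ expected work, an instance with at most $m$ edges that is equivalent with high probability and has $\Omega(w/\log m)$ fewer edges in expectation;*
- *(b) deterministically, with $\tilde O(m^2)$ work, an equivalent instance with $\Omega(w)$ fewer edges.*

High probability always refers to the size of the original input.

### 2.1 IsolatingCliques (proof sketch of Lemma 2.3)

Each cluster has a closest minimum cut separating it from the terminals. This cut has at most $2k$ vertices, so few neighboring clusters can meet it. It follows that most marked edges join clusters with the *same* closest cut.

These clusters form clique minors that are well linked to their common cut, and we can detect this by sampling without constructing the minors. We guess the volume $\alpha$ of the cut-off side, sample about $m/\alpha$ sources, and search locally from each. The handshaking lemma lets us replace all isolated sides at once.

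### 2.2 ShrinkOrSpread (proof sketch of Lemma 2.2)

We set aside the few vertices of very high degree and contract heavy stars among the low-degree vertices. Either the edges between clusters become spread, or few of them remain. In the second case the clusters have constant size and small total boundary. Unless they expose a spread minor in another way, we replace them by smaller equivalent graphs.

### 2.3 Putting everything together

**Theorem 2.4.** *For every fixed $k$, $k$-Disjoint Paths can be decided in $\tilde O(1)$ depth*

1. *with high probability, using $\tilde O(n+m)$ expected work, and*
2. *deterministically, using $\tilde O((n+m)^2)$ work.*

> **Schematic algorithm for Disjoint Paths**
>
> Take $D$ from Lemma 2.3. While $m\ge m_0$:
> 1. Run ShrinkOrSpread. If it returns an instance, continue with that instance.
> 2. Otherwise run IsolatingCliques on the spread minor, and continue with its output.
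>
> Solve the remaining constant-size instance by brute force.

**Correctness.** Every round returns an equivalent instance, with high probability in the randomized version.

**Work and depth.** Let $M$ be the size of the input. In the deterministic version each round removes a constant fraction of the edges, so there are $O(\log M)$ rounds. In the randomized version each round removes an $\Omega(1/\log M)$ fraction in expectation, and the edge count never grows. By Markov's inequality the loop ends within $O(\log^2M)$ rounds with high probability, and we stop it then. This proves Theorem 2.4. ∎

**Theorem 2.5.** *For every fixed $H$, $H$-Minor Testing can be solved deterministically in $O(n+m)$ time, and in $\tilde O(n+m)$ work and $\tilde O(1)$ depth.*

*Proof.* Repeat ShrinkOrSpread with $D=d(|V(H)|)+1$, where $d$ is defined in Fact 3.1. If it returns a spread minor, then $G$ has a $K_{|V(H)|}$ minor by the same fact, and we answer yes. Otherwise the sizes decrease geometrically to a constant. ∎

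### 2.4 Organization

Section 3 collects the cited theorems and the basic lemmas on cuts. Section 4 proves Lemma 2.3, and Section 5 proves Lemma 2.2. Two supporting proofs are in the appendices.

## 3 Preliminary

### 3.1 Basic Definitions

Graphs are simple. For a vertex set $U$, let $N(U)$ be the set of vertices outside $U$ with a neighbor in $U$, and let $N[U]=U\cup N(U)$. The *order* of $U$ is $|N(U)|$, and its *volume* is $\mathrm{vol}(U)=\sum_{v\in U}\deg(v)$. Order is a submodular function. We often use the fact that a connected set meeting $N[U]$ either lies in $U$ or meets $N(U)$.

We write $X$ for the set of terminals and $K=|X|$. Thus $K=2k$ for Disjoint Paths, and $X=\emptyset$ for minor testing. A *$K_t$-model* consists of $t$ disjoint, connected, pairwise adjacent *branch sets*.

Sorting, prefix sums, spanning forests and the standard operations on rooted trees take deterministic near-linear work and polylogarithmic depth.

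**Fact 3.1** ([Mad67]). *For every $t$ there is an integer $d(t)\ge1$ such that every graph of minimum degree greater than $d(t)$ has a $K_t$ minor. Consequently, if a set $\mathcal A$ of clusters spans more than $d(t)\sum_{a\in\mathcal A}\mu(a)$ marked edges, there is a $K_t$-model whose branch sets are unions of clusters of $\mathcal A$.*

For the consequence, repeatedly delete a cluster joined by marked edges to at most $d(t)$ remaining clusters. Deleting $a$ loses at most $d(t)\mu(a)$ marked edges, so the process cannot delete everything.

**Fact 3.2** ([RS95, (5.4)]). *Let $S$ be a vertex set of a graph $Q$, and let $Q$ have a $K_t$-model with $t\ge2|S|$. Suppose no separation $(A,B)$ of order less than $|S|$ has $S\subseteq A$ and a branch set inside $B\setminus A$. Then, for every partition of $S$, there are disjoint connected subgraphs of $Q$, one per part, each meeting $S$ exactly in its part.*

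### 3.2 Boundaried Graphs

A *boundaried graph* is a graph $P$ with a labeled vertex set $B$, its *boundary*. Its other vertices form its *interior*. Two boundaried graphs are *compatible* if they induce the same labeled graph on their boundaries. For compatible $F$ and $P$, the graph $F\oplus P$ is obtained by identifying the boundaries.

Compatible graphs $P,P'$ are *$h$-equivalent* if, for every compatible $F$, the graphs $F\oplus P$ and $F\oplus P'$ have the same minors with at most $h$ vertices and at most $h$ edges.

**Fact 3.3** ([BST23]). *For all $q$ and $h\ge q^2$ there is an integer $c$ such that every $K_q$-minor-free graph with boundary $B$ is $h$-equivalent to a graph with at most $c(|B|+1)$ vertices and edges.*

Baste, Sau and Thilikos state the linear vertex bound for every $K_q$-minor-free graph that is a minimum-size member of its equivalence class. When $h\ge q^2$, the whole class of a $K_q$-minor-free graph is $K_q$-minor-free, so their bound applies. The edge bound follows from Fact 3.1.

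**Lemma 3.4** (Transfer; proof in Appendix B). *For all $k,q$ there is an $h\ge q^2$ with the following property. If $P$ is $K_q$-minor-free, $P'$ is $h$-equivalent to $P$, and all terminals lie in $F$, then $F\oplus P$ and $F\oplus P'$ are equivalent instances of $k$-Disjoint Paths.*

### 3.3 Sides and Handshaking

A *source* is a nonempty connected set $a\subseteq V\setminus X$. An *$a$-side* is a set $Z$ with $a\subseteq Z\subseteq V\setminus X$. It is *tight* if every $a$-side properly contained in it has larger order.

Let $\lambda(a)\le K$ be the minimum order of an $a$-side. By submodularity, the $a$-sides of this order are closed under intersection. We denote the smallest by $Z(a)$. It is tight.

**Lemma 3.5** (Nesting). *If a source $b$ lies in $Z(a)$, then $Z(b)\subseteq Z(a)$.*

*Proof.* The union $Z(a)\cup Z(b)$ is an $a$-side, so it has order at least $\lambda(a)$. By submodularity, the $b$-side $Z(a)\cap Z(b)$ has order at most $\lambda(b)$. It therefore equals $Z(b)$. ∎

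An augmenting-path search from $a$ that gets stuck has explored a tight side. The next lemma is thus the path-handshaking lemma of [JM23], stated for cuts.

**Lemma 3.6** (Handshaking). *Let $Z$ be a tight $a$-side and $Z'$ a tight $a'$-side. If $a\cap N[Z']=\emptyset$ and $a'\cap N[Z]=\emptyset$, then $Z$ and $Z'$ are disjoint and no edge joins them.*

*Proof.* The set $A=Z\setminus N[Z']$ is an $a$-side, and $A'=Z'\setminus N[Z]$ is an $a'$-side. We have
$$N(A)\subseteq (N(Z)\setminus Z')\cup(N(Z')\cap Z),\qquad N(A')\subseteq (N(Z')\setminus Z)\cup(N(Z)\cap Z').$$
Hence $|N(A)|+|N(A')|\le|N(Z)|+|N(Z')|$. Tightness forces $A=Z$ and $A'=Z'$. ∎

**Lemma 3.7** (Closest cut; proof in Appendix A). *Let $Q$ be a graph, $a$ a connected set, and $T$ a vertex set disjoint from $a$. Let $\kappa$ be the minimum of $|N_Q(R)|$ over all $R$ with $a\subseteq R\subseteq V(Q)\setminus T$. In deterministic $\tilde O(|Q|)$ work and $\tilde O(1)$ depth, we can report that $\kappa>K$ or find the smallest minimizer $R$.*

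A set $b\subseteq Z$ is *full in $Z$* if every $Z'$ with $b\subseteq Z'\subseteq Z$ has order at least $|N(Z)|$. To *close* $Z$ is to delete it and make $N(Z)$ a clique.

**Lemma 3.8** (Closing). *Let $Z\subseteq V\setminus X$ have order at most $K$. Closing $Z$ turns a yes-instance into a yes-instance. If $G[Z]$ has a $K_{2K}$-model whose branch sets are full in $Z$, then closing $Z$ gives an equivalent instance.*

*Proof.* A subpath through $Z$ can be replaced by a clique edge, which proves the first claim.

Now take a solution after closing. Shortcut each path between its first and last vertex in $N(Z)$. The clique edges in use then form a matching. By fullness, Fact 3.2 applies to $G[N[Z]]$ with $S=N(Z)$. Use the partition into matched pairs and singletons. It gives disjoint paths that replace the matching edges and avoid the rest of $S$. ∎

## 4 IsolatingCliques (Proof of Lemma 2.3)

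Set
$$d=d(2K),\qquad \gamma=\frac1{24(K+1)},\qquad D=8d(K+1).$$

### 4.1 Local Search

**Lemma 4.1** (LocalSide). *Given $\alpha$, we can preprocess $G$ in $\tilde O(m)$ work to answer the following query in $\tilde O(\alpha)$ work. Given a source $a$ with $\mathrm{vol}(a)\le\alpha$, return $\bot$ or a tight $a$-side of order at most $K$ and volume at most $\alpha$. If $\mathrm{vol}(Z(a))\le\alpha$, the answer is $Z(a)$. Both procedures are deterministic and have $\tilde O(1)$ depth.*

*Proof.* **Preprocessing.** Let $Y_0=\emptyset$. For $i=0,\dots,K$, take a rooted spanning forest of $G-Y_i$ and cut it into *chunks*, bottom-up. A vertex becomes a *center* when it and its unassigned descendants have volume more than $\alpha$, and these vertices form its chunk. Whatever remains at a root forms one more chunk. Volumes are measured in $G$.

Removing the center splits the tree of a chunk into *branches*, each of volume at most $\alpha$. A chunk is *heavy* if its volume exceeds $(K+1)\alpha$. Let $Y_{i+1}$ consist of $Y_i$ and the centers of the heavy chunks. The *units* of level $i$ are the non-heavy chunks and the branches of the heavy chunks. They partition $V\setminus Y_{i+1}$, and each has volume at most $(K+1)\alpha$.

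To compute the chunks in parallel, process the paths of a heavy-path decomposition in $O(\log n)$ batches, deepest first. On each path, find the greedy segments by prefix sums, binary search and pointer jumping.

**Claim.** *Let $Z$ be connected, of order at most $K$ and volume at most $\alpha$. Then $Z$ avoids every $Y_i$, and at some level it meets at most $K+1$ units.*

If a center lies in $Z$, each of its branches lies in $Z$ or meets $N(Z)$. Its chunk then has volume at most $\alpha+K\alpha$ and is not heavy. This proves the first part.

Among the $K+1$ levels, choose one at which no heavy center lies in $N(Z)$. At most $K$ units meet $N(Z)$, and every other unit that meets $Z$ lies inside $Z$. Such a unit is not a chunk with a center, whose volume exceeds $\alpha$. It is not a branch of a heavy chunk either, since the center would lie in $N[Z]$. So it is the chunk left at the root of the one tree containing $Z$. This proves the claim.

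**Query.** Run the following at every level $i$. Give up if $a$ meets $Y_{i+1}$ or more than $K+1$ units. Otherwise let $U$ be the union of the units meeting $a$, and let $T=X\cup Y_{i+1}$.

1. Use Lemma 3.7 to find the smallest set $R$, with $a\subseteq R\subseteq U\setminus T$, that minimizes $|N(R)\cap(U\cup T)|$. Call the minimum $\kappa$, and give up if $\kappa>K$.
2. If $N(R)\subseteq U\cup T$, report $R$ and stop.
3. Otherwise choose $v\in N(R)\setminus(U\cup T)$ and branch. Either add the unit of $v$ to $U$, or add $v$ to $T$. Return to step 1, allowing at most $2K$ branching steps.

There are $O(1)$ branches, and each reads only the $O(\alpha)$ edges incident to $U$. Among the reported sets of volume at most $\alpha$, return one of minimum order, breaking ties by size. Return $\bot$ if there is none.

Every reported $R$ is tight, because on subsets of $R$ the minimized function equals the order.

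Suppose $Z=Z(a)$ has volume at most $\alpha$. It is connected, since it is tight. At the level given by the claim, follow the branch that adds the unit of $v$ exactly when $v\in Z$. Then $T$ avoids $Z$ throughout, so $Z\cap U$ is feasible and $\kappa\le\lambda(a)\le K$.

Adding a unit never decreases $\kappa$, because intersecting a feasible set with the old $U$ does not increase its value. This happens at most $K$ times, by the claim. Adding $v$ to $T$ increases $\kappa$, because every old minimizer contains $R$ and so is adjacent to $v$. This also happens at most $K$ times.

The branch therefore reports a tight $a$-side of order at most $\lambda(a)$, which must be $Z(a)$. The final selection returns it. ∎

### 4.2 Algorithm Details

For $Z\subseteq V\setminus X$, define:

- $w(Z)$, the number of marked edges whose two clusters lie in $Z$;
- $f(Z)$, the number of those edges whose two clusters are full in $Z$;
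- $\mu(Z)$, the sum of $\mu(a)$ over the clusters $a\subseteq Z$.

If $Z$ has order at most $K$ and $f(Z)>d\mu(Z)$, then Fact 3.1 gives a $K_{2K}$-model with full branch sets. In that case closing $Z$ is safe by Lemma 3.8, and at least $K^2$ edges are incident to $Z$.

For each marked edge $e$, fix one of its two clusters and call it $a(e)$.

> **IsolatingCliques**
>
> 1. Choose $\alpha$ uniformly from $2^1,\dots,2^{\lceil\log_2 2m\rceil}$. A marked edge $e$ is *eligible* if $a(e)$ has volume at most $\alpha$ and contains no terminal.
> 2. Sample each eligible edge independently with probability $p=1/(2(K+1)\alpha)$.
> 3. For each sampled $e$, let $Z_e=\mathrm{LocalSide}(a(e))$. Call $Z_e\ne\bot$ *isolated* if no other sampled edge $e'$ has $a(e')$ meeting $N[Z_e]$.
> 4. For each isolated side $Z$ with $w(Z)>0$ and at least $K^2$ incident edges, compute an estimate $\hat f$ of $f(Z)$ with additive error at most $\gamma w(Z)$. Accept $Z$ if $\hat f\ge2\gamma w(Z)+d\mu(Z)$.
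> 5. Close all accepted sides.

To compute $\hat f$, sample logarithmically many of the edges counted by $w(Z)$. Test their clusters for fullness using Lemma 3.7 with $T=N(Z)$. By Hoeffding's inequality the error bound holds with high probability.

### 4.3 Analysis of Algorithm

**Work and depth.** We sample $O(m/\alpha)$ edges in expectation and spend $\tilde O(\alpha)$ work on each. Every step has $\tilde O(1)$ depth.

**Correctness.** With high probability every accepted side has $f(Z)>d\mu(Z)$, so it is safe to close. By Lemma 3.6, isolated sides are pairwise disjoint and non-adjacent. Closing one therefore leaves the hypotheses of Lemma 3.8 intact for the others.

**Progress.** Closing an accepted side deletes at least $\max\{K^2,\mathrm{vol}(Z)/2\}$ edges and adds at most $K^2/2$. It saves at least $\mathrm{vol}(Z)/4$ edges. We show that the accepted sides have large total volume.

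Group the terminal-free clusters into *classes* according to the set $Z(a)$, which we call the *side* of the class. A class is *large* if it has more than $K$ clusters.

**Lemma 4.2.** *The sides of two large classes are nested, or are disjoint and non-adjacent.*

*Proof.* Let the sides be $Z$ and $Z'$. Choose a cluster $a$ in the first class that avoids $N(Z')$, and a cluster $b$ in the second that avoids $N(Z)$. If $a\subseteq Z'$ or $b\subseteq Z$, apply Lemma 3.5. Otherwise $a$ avoids $N[Z']$ and $b$ avoids $N[Z]$, and Lemma 3.6 applies. ∎

Call $Z$ *poor* if $f(Z)<3\gamma w(Z)+d\mu(Z)$. Call a marked edge *promising* if both its clusters belong to one large class whose side is not poor.

**Lemma 4.3.** *At least $w/(4K+4)$ marked edges are promising.*

*Proof.* We discard three kinds of marked edges, at most $K\mu$ of each kind.

- *Edges at a cluster containing a terminal.* There are at most $K$ such clusters. Each has at most $\mu(b)$ marked edges to each other cluster $b$.
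- *Other edges between clusters $a,b$ with $b\not\subseteq Z(a)$.* Such a $b$ meets $N(Z(a))$. So each $a$ has at most $K$ choices of $b$, accounting for at most $K\mu(a)$ edges.
- *Edges inside classes that are not large.* Each $a$ has at most $K\mu(a)$ of these.

For a remaining edge we have $b\subseteq Z(a)$ and $a\subseteq Z(b)$, so $Z(a)=Z(b)$ by Lemma 3.5. Hence at least $w-3K\mu\ge w/2$ marked edges lie inside large classes. For some $\lambda\in\{0,\dots,K\}$, at least $w/(2K+2)$ of them have a side of order $\lambda$. Call this set $E_\lambda$.

Consider the inclusion-maximal poor sides among the sides of edges of $E_\lambda$. They are disjoint by Lemma 4.2. If an edge of $E_\lambda$ has its side inside such a set $Z$, then both its clusters are full in $Z$, because all their sides have order at least $\lambda=|N(Z)|$. So the number of edges of $E_\lambda$ with a poor side is at most
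$$\sum_Zf(Z)\le3\gamma w+d\mu\le\frac{w}{4K+4}.$$
The other edges of $E_\lambda$ are promising. ∎

Fix a promising edge $e$, and let $Z=Z(a(e))$. With probability $\Omega(1/\log m)$ we have $\alpha/2<\mathrm{vol}(Z)\le\alpha$. Then $e$ is eligible. It is sampled with probability $p$, in which case $Z_e=Z$.

At most $\alpha$ eligible edges $e'$ have $a(e')\subseteq Z$. At most $K\alpha$ have $a(e')$ meeting $N(Z)$, since there are at most $K$ such clusters and each has volume at most $\alpha$. Thus $Z$ is isolated with probability at least $1-p(K+1)\alpha=1/2$.

Since $Z$ is not poor, it is then accepted with high probability, saving at least $\alpha/8$ edges. Each promising edge therefore contributes $\Omega(1/\log m)$ to the expected saving. Lemma 4.3 gives part (a).

**Deterministic version.** Compute $Z(a)$ and $\lambda(a)$ for all terminal-free clusters by Lemma 3.7 with $T=X$, using $\tilde O(m^2)$ work. By Lemma 3.5, a cluster $b\subseteq Z(a)$ is full in $Z(a)$ exactly when $\lambda(b)=\lambda(a)$. We can therefore evaluate $f$ exactly and identify the promising edges.

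Close the inclusion-maximal sides of promising edges. They satisfy $f(Z)>d\mu(Z)$, and they are disjoint and non-adjacent by Lemma 4.2. They contain every promising edge, so we save $\Omega(w)$ edges. This proves part (b). ∎

## 5 ShrinkOrSpread (Proof of Lemma 2.2)

Let $q=4D$. For Disjoint Paths, take $h$ from Lemma 3.4. For minor testing, let $h=\max\{q^2,|V(H)|,|E(H)|\}$. Take $c$ from Fact 3.3, and set
$$\varepsilon=\frac1{64cD},\quad \eta=\frac1{16cD},\quad L=4cD,\quad D'=8D^3,\quad r=\lceil4D\ln(1/\varepsilon)\rceil.$$
Let $s(\Delta)$ be the result of applying $x\mapsto x(x+1)$ to $\Delta$ a total of $r$ times. Choose constants $1=\Delta_0<\Delta_1<\dots<\Delta_{2/\varepsilon}$ such that
$$\frac3{\Delta_{i+1}}\le\min\Big\{\frac{\varepsilon}{D\,s(\Delta_i)},\ \frac{\eta}{8L\cdot4^{D'}}\Big\}.\tag{1}$$

A *piece* is an induced subgraph with a boundary that contains all its terminals and all its vertices with outside neighbors. To *compress* a $K_q$-minor-free piece is to replace it by the graph given by Fact 3.3. This preserves the answer, by definition for minor testing and by Lemma 3.4 for Disjoint Paths.

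Our pieces have constant size, so compression is a table lookup. They share only boundary vertices, and compression does not change edges between boundary vertices. They can therefore be compressed simultaneously.

### 5.1 Step 1: Choose the hubs

The degrees sum to $2m$. So for some $i<2/\varepsilon$, the vertices with degree in $(\Delta_i,\Delta_{i+1}]$ have total degree at most $\varepsilon m$. Fix this $i$, and let $s=s(\Delta_i)$.

The *hubs* $Y$ are the terminals and the vertices of degree more than $\Delta_{i+1}$. For large $m_0$ we have $|Y|\le3m/\Delta_{i+1}$. A non-hub is *medium* if its degree exceeds $\Delta_i$, and *low* if its degree is between $1$ and $\Delta_i$.

If at least $\varepsilon m$ edges join two hubs, mark them and take the hubs as singleton clusters. By (1), $\mu\le|Y|\le\varepsilon m/D$, so we return a spread minor.

### 5.2 Step 2: Cluster the low vertices

Start with singleton clusters, and let $E^*$ be the set of edges between different clusters. While $|E^*|>\varepsilon m$, do the following.

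1. If $|E^*|\ge D\mu$, return this spread minor.
2. Otherwise, weight each pair of adjacent clusters by the number of edges between them. Each cluster selects its heaviest incident pair, with ties broken by a fixed order on pairs.
3. The selected pairs form a forest of weight at least $\mu/2$. Split it into two star forests by parity of depth, and merge the clusters along the heavier one.

Each iteration removes at least $\mu/4>|E^*|/(4D)$ edges from $E^*$, so there are at most $r$ iterations. A volume bound of $x$ becomes at most $x(x+1)$ in one iteration. The final clusters thus have volume at most $s$.

### 5.3 Step 3: Compress the clusters

For a cluster $C$, let $Y_C$ be the set of adjacent hubs. There are two exceptional kinds of clusters.

- **$|Y_C|\ge2D$.** Suppose there are $\nu\ge\varepsilon m/s$ of these. Add the hubs as singleton clusters, and mark one edge from each such $C$ to each hub in $Y_C$. There are at least $2D\nu$ marked edges, and $\mu\le\nu+|Y|\le2\nu$. Return this spread minor.
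- **$G[C]$ has a $K_{2D+1}$ minor.** Suppose there are at least $\varepsilon m/s$ of these. Take the branch sets of one model in each, and mark one edge for each pair of branch sets in a model. This marked minor is $D$-spread, and we return it.

Otherwise the exceptional clusters have total volume at most $2\varepsilon m$. Call the other clusters *ordinary*.

Let $b_C$ be the number of vertices of $C$ with a neighbor outside $C\cup Y_C$. Such a neighbor is medium or lies in another cluster, so $\sum_Cb_C\le3\varepsilon m$.

For an ordinary cluster $C$, take the piece $G[C\cup Y_C]$, with boundary consisting of $Y_C$ and these $b_C$ vertices. It is $K_q$-minor-free, since deleting at most $2D-1$ vertices leaves no $K_{2D+1}$ minor. Compression leaves it with at most $c(2D+b_C)$ edges.

At most $5\varepsilon m$ edges lie outside these pieces. They are incident to medium vertices, join different clusters, join two hubs, or are incident to exceptional clusters.

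If there are at most $m/(8cD)$ ordinary clusters, compress all their pieces. The resulting instance has at most
$$5\varepsilon m+m/4+3c\varepsilon m\le m/2$$
edges, and we return it.

### 5.4 Step 4: Handle the components attached to hubs

In the remaining case, at least $m/(8cD)-3\varepsilon m\ge\eta m$ ordinary clusters have $b_C=0$. Each is a component of $G-Y$ with fewer than $2D$ neighbors and at least one incident edge. Group them by $Y_C$, and split each group into batches of $L$ components, with fewer than $L$ left over.

A batch together with its common neighborhood is a $K_q$-minor-free piece with boundary $Y_C$. Compressing it replaces at least $L$ edges by at most $2cD=L/2$. If the batches contain at least $\eta m/2$ components, compress them all and return. This saves at least $\eta m/4$ edges.

Otherwise there are $\nu\ge\eta m/(2L)$ distinct neighborhoods. Select one component for each. For hubs $x\ne y$, let $u(x,y)$ count the selected components adjacent to both. Form a graph $\Gamma$ on $Y$ by joining each $x$ to the $D'$ hubs with the largest positive values $u(x,\cdot)$, or to all such hubs if there are fewer.

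The graph $\Gamma$ is $2D'$-degenerate. It therefore has at most $4^{D'}|Y|+1$ cliques, counting the empty one. By (1), this is at most $\nu/2$ for large $m_0$. So at least $\nu/2$ selected components have two neighbors $x,y$ that are not adjacent in $\Gamma$.

Start with the hubs as singleton clusters. Add each such component to the cluster of its $x$, and mark one edge from it to its $y$. If the clusters of $x$ and $y$ are joined by marked edges, there are at most $u(x,y)$ of them. Since $xy\notin\Gamma$, this is at most $\frac1{D'}\sum_zu(x,z)$, and likewise for $y$. Hence
$$\mu\le\frac1{D'}\sum_{x,z}u(x,z)\le\frac{4D^2\nu}{D'}=\frac{\nu}{2D}\le\frac{|E^*|}{D}.$$
Return this spread minor.

### 5.5 Analysis of Algorithm

Every outcome saves or marks at least $\beta m$ edges, for a constant $\beta>0$.

The algorithm performs a constant number of operations of three kinds: computations on forests, lookups on constant-size graphs, and sorts of $O(m)$ constant-length tuples of integers of size $O(m)$. Sorting handles the edge multiplicities, the grouping by neighborhood and the adjacency queries.

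Each operation takes $\tilde O(m)$ work and $\tilde O(1)$ depth. Sequentially, with radix sort, each takes $O(m)$ time. ∎

## Appendix A: Proof of Lemma 3.7

Contract $a$ to a vertex $s$, and add a vertex $t$ adjacent to all of $T$. Then $\kappa$ is the minimum size of an $s$–$t$ vertex separator.

For fixed $j$, the algorithm of Khuller and Schieber [KS91] finds $j$ internally disjoint $s$–$t$ paths, or shows that there are none, in deterministic near-linear work and logarithmic depth. Running it for all $j\le K+1$, we either learn that $\kappa>K$ or obtain a maximum family $P_1,\dots,P_\kappa$.

A minimum separator consists of one internal vertex $x_i$ from each $P_i$. A *bridge* is a component left after deleting the paths, or an edge with both ends on the paths. Its *attachments* are its neighbors or its ends, respectively. A vector $x$ is a separator exactly when no bridge attaches both strictly before some $x_i$ and strictly after some $x_l$.

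For an internal vertex $v$ of $P_i$, consider the bridges that attach to $P_i$ strictly before $v$. Let $g_l(v)$ be their last attachment on $P_l$, and put $g_l(t)=t$. These values are prefix maxima, and $x$ is a separator exactly when $g_l(x_i)\le x_l$ for all $i,l$.

The map $\Phi(x)_l=\max_ig_l(x_i)$ is monotone and satisfies $\Phi(x)\ge x$. Iterating it from the neighbors of $s$ on the paths reaches the least separating vector within $|V(Q)|$ steps. Since each $g_l$ is monotone along each path, the iterates can be computed by doubling:
$$g^{(2j)}_l(v)=\max_i\,g_l^{(j)}\big(g_i^{(j)}(v)\big).$$

After deleting a separating vector, the component of $s$ consists of the strict prefixes of the paths and the bridges attached to them. The least vector therefore gives the smallest minimizer $R$. ∎

## Appendix B: Proof of Lemma 3.4

Let $p=q+3K+1$ and $h=K(p+K)^2$. Then $P'$ is also $K_q$-minor-free. By symmetry, it suffices to show that if $F\oplus P$ has a solution, so does $F\oplus P'$.

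Choose a solution with the fewest edges outside $P$. Let $F_0$ consist of the graph induced on the boundary, the terminals, and these outside edges, each subdivided once. Put $J=F_0\oplus P$. Then $J$ has a solution, and every solution of $J$ uses all the subdivision vertices.

**$J$ has no $K_p$ minor.** Suppose it has a $K_p$-model. Among the terminal-free sets that contain a branch set, choose $Z$ of minimum order and, subject to that, inclusion-minimal. Its order $\lambda$ is at most $K$.

All branch sets avoiding $N(Z)$ lie in $Z$, and there are at least $p-K\ge q$ of them. Without its subdivision vertices, $J$ is $P$ together with isolated vertices. So $Z$ contains a subdivision vertex $v$.

Every subset of $Z-v$ that contains a branch set has order at least $\lambda+1$ in $J$, and hence at least $\lambda$ in $J-v$. Thus, in $J-v$, the set $Z-v$ has neighborhood $N(Z)$ and contains at least $p-K-1\ge2K$ full branch sets.

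Closing $Z-v$ in $J-v$ gives the same graph as closing $Z$ in $J$. By Lemma 3.8, $J-v$ has a solution, which is a contradiction.

By $h$-equivalence, $J'=F_0\oplus P'$ has no $K_p$ minor either.

**Encoding the terminals.** Number the terminals $1,\dots,K$. Obtain $F_1$ from $F_0$ by attaching to terminal $i$ a *gadget*: a clique on $p+i$ vertices consisting of the terminal and new vertices. Let $H^*$ consist of disjoint cliques $K_{p+1},\dots,K_{p+K}$, together with one edge between the two cliques of each terminal pair.

The graph $H^*$ has at most $h$ vertices and edges, and it is a minor of $F_1\oplus P$. It is therefore a minor of $F_1\oplus P'$.

A clique model restricts to a model within a single block. Since $J'$ has no $K_p$ minor, the model of $K_{p+i}$ restricts to a gadget. By downward induction on $i$, it uses all vertices of gadget $i$, one per branch set, because the larger gadgets are already used up.

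Only the branch set containing terminal $i$ can have a vertex or a neighbor outside gadget $i$. The extra edges of $H^*$ therefore join the branch sets of paired terminals. This gives $k$ disjoint paths in $J'$, and hence in $F\oplus P'$. ∎

## References

- [BH98] H. Bodlaender, T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. *SIAM J. Comput.* 27, 1998.
- [BST23] J. Baste, I. Sau, D. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.* 52, 2023.
- [CHILP17] S. Chechik, T. Hansen, G. Italiano, V. Loitzenbauer, N. Parotsidis. Faster algorithms for computing maximal 2-connected subgraphs in sparse directed graphs. SODA 2017.
- [CHW08] A. Czygrinow, M. Hańćkowiak, W. Wawrzyniak. Fast distributed approximations in planar graphs. DISC 2008.
- [EK14] M. Elberfeld, K. Kawarabayashi. Embedding and canonizing graphs of bounded genus in logspace. STOC 2014.
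- [FLMS12] F. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar F-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
- [FNSYY20] S. Forster, D. Nanongkai, T. Saranurak, L. Yang, S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
- [JM23] Y. Jiang, S. Mukhopadhyay. Finding a small vertex cut on distributed networks. STOC 2023; arXiv:2302.11651.
- [JY25] Y. Jiang, C. Yun. Parallel small vertex connectivity in near-linear work and polylogarithmic depth. arXiv, 2025.
- [KKR12] K. Kawarabayashi, Y. Kobayashi, B. Reed. The disjoint paths problem in quadratic time. *J. Combin. Theory Ser. B* 102, 2012.
- [KLR15] K. Kawarabayashi, Z. Li, B. Reed. Connectivity preserving iterative compaction and finding 2 disjoint rooted paths in linear time. arXiv, 2015.
- [KMV92] S. Khuller, S. Mitchell, V. Vazirani. Processor efficient parallel algorithms for the two disjoint paths problem and for finding a Kuratowski homeomorph. *SIAM J. Comput.* 21, 1992.
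- [Kor25a] T. Korhonen. Linear-time algorithms for k-edge-connected components, k-lean tree decompositions, and more. STOC 2025.
- [Kor25b] T. Korhonen. Dynamic treewidth in logarithmic time. FOCS 2025.
- [KPS24] T. Korhonen, M. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. FOCS 2024.
- [KS91] S. Khuller, B. Schieber. Efficient parallel algorithms for testing k-connectivity and finding disjoint s–t paths in graphs. *SIAM J. Comput.* 20, 1991.
- [LNPSY21] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak, S. Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.
- [LP20] J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
- [Mad67] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.* 174, 1967.
- [RRSS93] B. Reed, N. Robertson, A. Schrijver, P. Seymour. Finding disjoint trees in planar graphs in linear time. In *Graph Structure Theory*, 1993.
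- [RS95] N. Robertson, P. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
- [RS04] N. Robertson, P. Seymour. Graph minors. XX. Wagner's conjecture. *J. Combin. Theory Ser. B* 92, 2004.
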